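\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\divf}{\operatorname{div}_f}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Rigidity of the Euclidean factor of shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study gradient shrinking Ricci solitons which are close, on a large compact set, to a cylinder $N\times\R^q$. We prove that they split off $\R^q$ exactly, provided that finitely many explicit quadratic forms on $N$ are positive. The factor $N$ need not be Einstein, compact or isolated. The result applies to every compact Einstein factor, to every compact shrinking K\"ahler--Ricci soliton surface, and to every linearly stable four-dimensional shrinking soliton of bounded curvature, such as the blowdown soliton of Feldman, Ilmanen and Knopf. The proof rests on a Bochner identity weighted by the potential function and needs no gauge fixing. We deduce that Cao's conjecture on constant scalar curvature holds near every rigid soliton, in all dimensions, and we obtain a gap theorem for the second fundamental form of the focal set.
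\end{abstract}

\maketitle

\section{Introduction and main results}

A \emph{shrinker} is a complete connected Riemannian manifold $(M^n,g)$ with a function $f$ such that
\begin{align}\label{eq_soliton}
\Ric+\nabla^2f=\frac12g,\qquad R+|\nabla f|^2=f.
\end{align}
The second equation only fixes the additive constant in $f$. If $(N^k,g_N,f_N)$ is a shrinker, so is the \emph{cylinder} $N\times\R^q$, with potential $f_N+|x|^2/4$. A shrinker is \emph{rigid}, in the sense of Petersen and Wylie \cite{pw}, if it is a finite quotient of a cylinder over a compact Einstein manifold. The same word is often used for a shrinker which has no other shrinkers nearby. We call the latter \emph{isolated}.

A conjecture of Cao predicts that all shrinkers of constant scalar curvature are rigid. On such a shrinker, the minimum set $F$ of $f$ is a closed connected submanifold of dimension $2R$, the focal set \cite{cz4,flgr}. The conjecture is known in dimension four \cite{cz4}, in dimension five and when $\dim F\le3$ (see \cite{hor1} and the references there), and in the K\"ahler case \cite{kahler}. Li, Li, Ou, Qu, Wu and Zhou \cite{lloqwz} showed that it holds whenever $F$ is totally geodesic. Hor\'acio \cite{hor2} carried this criterion and the case $\dim F\le 3$ over to compact quasi-Einstein manifolds with boundary. In the soliton case, what has to be produced is an exact Euclidean factor. This leads to a question which makes sense with no hypothesis on the scalar curvature: \emph{must a shrinker which is close to $N\times\R^q$ on a large compact set split off $\R^q$?}

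This question is central in the study of singularities of the Ricci flow. The Gaussian soliton is isolated by a theorem of Yokota \cite{yokota}. Li and Wang \cite{lwcyl} proved the same for $\mathbb{S}^{n-1}\times\R$, and Colding and Minicozzi \cite{cm} did so for all round cylinders and a class of other Einstein factors. Li and Zhang \cite{lz} treated $H$-stable Einstein factors with an obstruction of order three, together with quotients. Recently, Fang and Li \cite{fl} proved that a cylinder over a compact Einstein manifold is isolated as soon as that manifold is, and Li \cite{li} proved strong uniqueness of tangent flows for every compact Einstein factor. In all these theorems $N$ is compact and Einstein.

Our goal is to answer the question for factors which need be neither. On a shrinker $N^k$, let $\Delta_f=\Delta-\nabla_{\nabla f}$, and let $\cL=\Delta_f+2\Rm$ be the stability operator on symmetric $2$-tensors. For each integer $d\ge1$, set
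\begin{align*}
E_d(N)&=\Big\{h\in L^2(e^{-f}\mathrm{d}V):\ \divf h=0,\ \ \cL h=\frac d2h\Big\},\\
Q_d(h)&=\int_N\Big(f-\frac k2+d\Big)|h|^2e^{-f}\mathrm{d}V.
\end{align*}
We say that $N$ is of \emph{positive type} if $Q_d(h)>0$ for every $d\geq1$ and every nonzero $h\in E_d(N)$. \emph{Negative type} is defined by the opposite inequality. Since $f>0$ except possibly at one point, positivity is automatic for $d\ge k/2$.

Convergence of shrinkers means smooth pointed Cheeger--Gromov convergence of the metrics and the potentials. Thus it concerns compact sets only. For sequences with entropy bounded below and a smooth limit, it follows from pointed Gromov--Hausdorff convergence \cite{llw}. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $N$ be a shrinker of positive type with bounded curvature, compact or not. If shrinkers $M_i$ converge to $N\times\R^q$, then for all large $i$ there is a shrinker $N_i$ such that $M_i$ is isometric to $N_i\times\R^q$.
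\end{theorem}

Nothing is assumed about the curvature or the topology of $M_i$ at infinity. For compact factors we can allow quotients and either sign.

\begin{theorem}\label{thm_quotient}
Let $N$ be a compact shrinker of positive or negative type, and let $\Gamma$ be a finite group acting freely on $N\times\R^q$ by isometries which preserve the potential. If shrinkers $M_i$ converge to $(N\times\R^q)/\Gamma$, then for all large $i$ the shrinker $M_i$ is a quotient of $N_i\times\R^q$ by an action of $\Gamma$, where the $N_i$ are compact shrinkers converging to $N$. In particular, if $N$ is isolated, so is $(N\times\R^q)/\Gamma$.
\end{theorem}

The hypothesis can often be checked with little or no knowledge of the spaces $E_d$. Recall that $\Ric\in E_2(N)$. Call $N$ \emph{nonresonant} if $\Ric$ spans $\bigoplus_dE_d(N)$. This holds when $N$ is \emph{linearly stable} \cite{chi}, that is, when $\cL\le0$ on the $\divf$-free tensors orthogonal to $\Ric$.

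\begin{proposition}\label{prop_examples}
A shrinker $N^k$ with bounded curvature is of positive type in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $R>(k-2)/2$ at a minimum point of $f$. This includes all compact Einstein shrinkers and all compact K\"ahler shrinkers of complex dimension two.
\item $k=4$ and $E_1(N)=0$. This includes the linearly stable four-dimensional case.
\item $N$ is nonresonant and $\Ric\ge0$.
\end{enumerate}
Moreover, a nonresonant $N$ is of positive or negative type unless the mean of $(f-k/2)^3$ with respect to $e^{-f}\mathrm{d}V$ is exactly $k$.
\end{proposition}

Case (i) covers the Koiso--Cao and Wang--Zhu solitons. Case (ii) covers the noncompact blowdown soliton of Feldman, Ilmanen and Knopf \cite{fik}, which is linearly stable by a theorem of Naff and Ozuch \cite{no}. As far as we know, these are the first results of this kind for non-Einstein or noncompact factors. For Einstein factors our theorems overlap with \cite{fl,li}, and we do not claim the isolation statement as new in that case.

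We now return to constant scalar curvature. Here it matters that the Einstein factor is arbitrary and that quotients are allowed. We write $\II$ for the second fundamental form of $F$.

\begin{theorem}\label{thm_cao}
In every dimension $n$, the rigid shrinkers form an open and closed subset of the space of shrinkers with constant scalar curvature. Moreover, given $\Lambda,v>0$, there is $\eta=\eta(n,\Lambda,v)>0$ such that every $n$-dimensional shrinker with constant scalar curvature satisfying
\[
|\Rm|\le\Lambda,\qquad \vol(F)\ge v,\qquad \int_F|\II|^2\,\mathrm{d}V_F\le\eta
\]
is rigid.
\end{theorem}

So a counterexample to Cao's conjecture cannot arise by deforming a rigid soliton, and the criterion of \cite{lloqwz} tolerates a small error. We do not prove the conjecture itself. Nor do we know whether the sign hypothesis in Theorem \ref{thm_main} can be removed.

Our last result is effective, and it needs neither a smooth limit nor a noncollapsing assumption. The nonzero eigenvalues of $-\Delta_f$ on functions are at least $1/2$, and the multiplicity of $1/2$ is the dimension of the Euclidean factor \cite{czeig}.

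\begin{theorem}\label{thm_gap}
Let $M^n$ be a shrinker and $p$ a minimum point of $f$. If $a=R(p)-(n-2)/2$ is positive, then $-\Delta_f$ has no eigenvalue in the interval $\big(\frac12,\frac12+\frac{a^2}{8n}\big)$.
\end{theorem}

\subsection*{Strategy of proof}
As in \cite{cm}, we detect almost splitting through an eigenfunction $u$ whose eigenvalue is close to $1/2$, and we use that $\nabla^2u$ is an eigentensor of $\cL$. The additional observation is that $\psi=f-n/2$ is an exact eigenfunction on every shrinker. Testing the Bochner formula against $\psi$ shows that, if $\nabla^2u\not\equiv0$, the mean of $\psi$ with respect to $|\nabla^2u|^2e^{-f}\mathrm{d}V$ is close to $-1$, however small $\nabla^2u$ may be.

Since $\psi$ is proper, the normalized Hessians cannot escape to infinity. They converge to a nonzero eigentensor on the cylinder, for which the mean of $\psi$ is at most $-1$. A Hermite expansion shows that this is impossible when $N$ is of positive type.

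For quotients, the covering of the limit is not known to extend to all of $M_i$. We obtain it from a localized form of the identity and pseudolocality. The idea of enlarging the controlled region by pseudolocality is taken from \cite{cm,lwcyl,lz}.

Section \ref{sec_prelim} collects the basic estimates. Section \ref{sec_bochner} contains the weighted identity and the proof of Theorem \ref{thm_gap}. Theorems \ref{thm_main} and \ref{thm_quotient} are proved in Sections \ref{sec_cyl} and \ref{sec_quot}, and the remaining statements in Section \ref{sec_final}.

\section{Preliminaries}\label{sec_prelim}

Integrals written without a measure are taken with respect to $e^{-f}\mathrm{d}V$. We write $\divf h=\operatorname{div}h-h(\nabla f,\cdot)$, and the action of $\Rm$ on symmetric tensors is normalized by $\Rm(g)=\Ric$. On a shrinker $M^n$ we have $R\ge0$ \cite{chen}. By the strong maximum principle, $R>0$ unless $M$ is Gaussian. With $\psi=f-n/2$, equation \eqref{eq_soliton} gives
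\begin{align}\label{eq_psi}
|\nabla f|^2\le f,\qquad \Delta_f\psi=-\psi.
\end{align}
If $p$ is a minimum point of $f$ and $r$ is the distance to $p$, then \cite{caozhou,hm}
\begin{align}\label{eq_growth}
\tfrac14(r-C_n)_+^2\le f\le\tfrac14(r+C_n)^2,\qquad \vol B(p,\rho)\le C_n\rho^n.
\end{align}
In particular, if $M_i\to M$ and $b$ is fixed, then the sets $\{f_i\le b\}$ eventually lie in the image of a fixed compact subset of $M$ under the comparison maps.

The spectrum of $\Delta_f$ on functions is discrete \cite{czeig}. Suppose that $\Delta_fu=-\sigma u$, and put $\varepsilon=\sigma-\frac12$. The Bochner formula and the standard commutation rules on a shrinker (see \cite{cm} or \cite[Section 2]{lz}) give
\begin{align}
\Delta_fu^2&=2|\nabla u|^2-2\sigma u^2, & \Delta_f|\nabla u|^2&=2|\nabla^2u|^2-2\varepsilon|\nabla u|^2,\label{eq_bochner}\\
\cL\nabla^2u&=(1-\sigma)\nabla^2u, & \divf\nabla^2u&=-\varepsilon\,\mathrm{d}u.\label{eq_commute}
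\end{align}

\begin{lemma}\label{lem_weight}
Every compactly supported Lipschitz tensor $T$ satisfies
\begin{align}\label{eq_weight}
\int f|T|^2\le4\int|\nabla T|^2+n\int|T|^2.
\end{align}
If $\phi$ is a compactly supported Lipschitz function and $T$ is a smooth tensor with $\inner{\Delta_fT}{T}\ge-A|T|^2$ on the support of $\phi$, then
\begin{align}\label{eq_weight2}
\int f\phi^2|T|^2\le\int\big(4|\nabla\phi|^2+(4A+n)\phi^2\big)|T|^2.
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq_psi},
\[
\int\psi|T|^2=\int\inner{\nabla f}{\nabla|T|^2}\le\frac12\int f|T|^2+2\int|\nabla T|^2,
\]
which is \eqref{eq_weight}. For \eqref{eq_weight2}, apply this to $\phi T$ and use
$\int|\nabla(\phi T)|^2=\int|\nabla\phi|^2|T|^2-\int\phi^2\inner{\Delta_fT}{T}$.
\end{proof}

\begin{lemma}\label{lem_moments}
If $u$ is an $L^2$ eigenfunction of $\Delta_f$, then $\int f^j(u^2+|\nabla u|^2+|\nabla^2u|^2)<\infty$ for every integer $j\ge0$.
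\end{lemma}

\begin{proof}
Fix a smooth function $\zeta\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Apply \eqref{eq_weight2} to $u$ with $\phi=\zeta(f/t)(1+f)^{j/2}$, and let $t\to\infty$. By induction on $j$, all the integrals $\int f^ju^2$ are finite.

Next let $\phi=\zeta(f/t)(1+f)^j$. By \eqref{eq_psi}, $|\Delta_f\phi|\le C(1+f)^j$ uniformly in $t\geq1$. Multiply the first equation in \eqref{eq_bochner} by $\phi$, integrate by parts and let $t\to\infty$. This gives the claim for $\nabla u$. The second equation then gives it for $\nabla^2u$.
\end{proof}

\section{A Bochner identity weighted by the potential}\label{sec_bochner}

The first identity below is classical. The whole article depends on the second one, and on the fact that both carry the same factor $\varepsilon$.

\begin{proposition}\label{prop_identity}
Let $\Delta_fu=-\sigma u$ on a shrinker, with $\int u^2=1$ and $\varepsilon=\sigma-\frac12$. Then
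\begin{align}
\int|\nabla^2u|^2&=\varepsilon\sigma,\label{eq_id1}\\
\int\psi|\nabla^2u|^2&=-\varepsilon(1-\sigma)\int\psi u^2,\label{eq_id2}\\
\int\psi u^2&=2\sigma+2\int u\Delta u.\label{eq_id3}
\end{align}
\end{proposition}

\begin{proof}
Lemma \ref{lem_moments} justifies the integrations by parts. Integrating \eqref{eq_bochner} gives $\int|\nabla u|^2=\sigma$ and then \eqref{eq_id1}. Now multiply both equations in \eqref{eq_bochner} by $\psi$ and use $\Delta_f\psi=-\psi$. We find
\[
-\int\psi u^2=2\int\psi|\nabla u|^2-2\sigma\int\psi u^2,\qquad
-\int\psi|\nabla u|^2=2\int\psi|\nabla^2u|^2-2\varepsilon\int\psi|\nabla u|^2.
\]
The first says that $\int\psi|\nabla u|^2=\varepsilon\int\psi u^2$. The second says that $\int\psi|\nabla^2u|^2=(\sigma-1)\int\psi|\nabla u|^2$. Together they give \eqref{eq_id2}. Finally, $\int\psi u^2=2\int u\inner{\nabla f}{\nabla u}$ and $\inner{\nabla f}{\nabla u}=\Delta u+\sigma u$, which proves \eqref{eq_id3}.
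\end{proof}

Suppose that $\varepsilon>0$, and let $h=\nabla^2u/\sqrt{\varepsilon\sigma}$. Since $(\Delta u)^2\le n|\nabla^2u|^2$, Proposition \ref{prop_identity} shows that
\begin{align}\label{eq_mean}
\int|h|^2=1,\qquad \int\psi|h|^2=-(1-2\varepsilon)(1+\omega),\qquad\text{where } |\omega|\le\sqrt{n\varepsilon/\sigma}\le\sqrt{2n\varepsilon}.
\end{align}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
We have $\min f=R(p)$, so $\psi\ge a-1$. Also $a\le1$, because $\int\psi=0$. Let $\frac12+\varepsilon$ be an eigenvalue with $\varepsilon>0$. We may assume that $2n\varepsilon<1$, since otherwise $\varepsilon\geq a^2/(8n)$. Then \eqref{eq_mean} gives
\[
1-a\ge(1-2\varepsilon)\big(1-\sqrt{2n\varepsilon}\big)\ge1-2\sqrt{2n\varepsilon}.
\]
Hence $\varepsilon\ge a^2/(8n)$.
\end{proof}

\section{Eigentensors on cylinders}\label{sec_cyl}

In this section, $N^k$ is a shrinker with bounded curvature and $n=k+q$. On $N\times\R^q$ we have $\psi=\psi_N+\psi_0$, where $\psi_N=f_N-k/2$ and $\psi_0=|x|^2/4-q/2$. Let $H_\beta$, $\beta\in\mathbb{Z}_{\geq0}^q$, be the Hermite polynomials, orthonormal for $e^{-|x|^2/4}\mathrm{d}x$. They satisfy $\Delta_fH_\beta=-\frac{|\beta|}{2}H_\beta$. Their recurrence relation gives
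\begin{align}\label{eq_hermite}
\psi_0H_\beta=|\beta|H_\beta+\big(\text{a combination of the }H_\gamma\text{ with }|\gamma|=|\beta|\pm2\big).
\end{align}

\begin{proposition}\label{prop_linear}
Let $h$ be an $L^2$ symmetric $2$-tensor on $N\times\R^q$ with $\cL h=\frac12h$ and $\divf h=0$. Then $h$ is a finite sum $\sum_\beta H_\beta h_\beta$ with $h_\beta\in E_{|\beta|+1}(N)$, and
\begin{align}\label{eq_linear}
\int(\psi+1)|h|^2=\sum_\beta Q_{|\beta|+1}(h_\beta).
\end{align}
\end{proposition}

\begin{proof}
Expand $h=\sum H_\beta h_\beta$, where each $h_\beta$ is an $L^2$ section of $\operatorname{Sym}^2(T^*N\oplus\R^q)$ over $N$. Test the equation against $H_\beta$ times a compactly supported section over $N$; a cutoff in $x$ can be removed because $h\in L^2$. It follows that $h_\beta$ is a weak, hence smooth, solution of
\[
\Delta_{f_N}h_\beta+2\Rm(h_\beta)=\frac{|\beta|+1}{2}h_\beta .
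\]
As $N$ is complete with bounded curvature, a cutoff argument gives $\nabla h_\beta\in L^2$ and allows integration by parts. This has three consequences. First, $h_\beta=0$ for large $|\beta|$. Second, $h_\beta$ and $h_\gamma$ are orthogonal in $L^2$ if $|\beta|\ne|\gamma|$. Third, $\int f_N|h_\beta|^2<\infty$, by \eqref{eq_weight}.

Let $w$ be a component of $h_\beta$ with at least one Euclidean entry. The curvature term has no such component, so $\Delta_{f_N}w=\frac{|\beta|+1}{2}w$. Pairing with $w$ gives $w=0$. Thus $h_\beta$ is a tensor on $N$. The equation $\divf h=0$ now says that each $h_\beta$ is $\operatorname{div}_{f_N}$-free, so $h_\beta\in E_{|\beta|+1}(N)$.

By orthonormality of the $H_\beta$, we have $\int\psi_N|h|^2=\sum\int_N\psi_N|h_\beta|^2$. By \eqref{eq_hermite} and the orthogonality of the $h_\beta$ in different degrees, $\int\psi_0|h|^2=\sum|\beta|\int_N|h_\beta|^2$. This proves \eqref{eq_linear}.
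\end{proof}

We state the compactness step with cutoffs, as needed in Section \ref{sec_quot}.

\begin{lemma}\label{lem_limit}
Let $\Omega_i$ be shrinkers, or finite covers of sublevel sets of the potentials of shrinkers, which converge to $N\times\R^q$. Assume that, for each $b$, the sets $\{f_i\le b\}$ eventually lie in the image of a fixed compact set. Let $0\le\chi_i\le1$ be equal to $1$ on $\{f_i\le c_i\}$, where $c_i\to\infty$. Suppose that there are symmetric tensors $h_i$ and constants $\tau_i\to\frac12$ with
\[
\cL h_i=\tau_ih_i,\qquad \divf h_i\to0\ \text{ in }L^2_{\mathrm{loc}},\qquad \int\chi_i|h_i|^2=1,\qquad \int\chi_i\psi_i|h_i|^2\to-1.
\]
Then $N$ is not of positive type. If in addition $\int\chi_if_i^2|h_i|^2$ is bounded, then $N$ is not of negative type either.
\end{lemma}

\begin{proof}
By interior elliptic estimates, a subsequence of $h_i$ converges locally smoothly to a tensor $h$ with $\cL h=\frac12h$ and $\divf h=0$. Since $f_i\ge0$ and $\int\chi_if_i|h_i|^2\to\frac n2-1$, we have
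\[
\int_{\{f_i>b\}}\chi_i|h_i|^2\le\frac{n}{2b}
\]
for large $i$. Hence $\int|h|^2=1$. Fatou's lemma gives $\int f|h|^2\le\frac n2-1$, that is, $\int(\psi+1)|h|^2\le0$. Under the additional hypothesis, the tails of $\int\chi_if_i|h_i|^2$ are also uniformly small, and so $\int(\psi+1)|h|^2=0$. Both conclusions follow from \eqref{eq_linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume that $q\geq1$. Let $0=\sigma_{i,0}<\sigma_{i,1}\le\cdots$ be the eigenvalues of $-\Delta_f$ on $M_i$. By \eqref{eq_id1}, $\sigma_{i,1}\ge\frac12$. Cut off the functions $1,x_1,\dots,x_q$ outside a large compact set and transplant them to $M_i$. The min-max principle then gives $\sigma_{i,q}\to\frac12$.

Suppose that $\varepsilon_i=\sigma_{i,q}-\frac12$ is positive along a subsequence. Let $u_i$ be a corresponding eigenfunction of unit norm, and let $h_i=\nabla^2u_i/\sqrt{\varepsilon_i\sigma_{i,q}}$. By \eqref{eq_commute} and \eqref{eq_mean},
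\[
\cL h_i=\Big(\frac12-\varepsilon_i\Big)h_i,\qquad \int|\divf h_i|^2=\varepsilon_i,\qquad \int|h_i|^2=1,\qquad\int\psi_i|h_i|^2\to-1.
\]
This contradicts Lemma \ref{lem_limit} with $\chi_i=1$.

Thus, for large $i$, there are $q$ orthonormal eigenfunctions with eigenvalue $\frac12$. By \eqref{eq_id1} their gradients are parallel, and hence pointwise orthogonal. They split $M_i$ isometrically as $N_i\times\R^q$. Each of them satisfies $\inner{\nabla f_i}{\nabla u}=\frac12u$, so $f_i=f_{N_i}+|x|^2/4$ and $N_i$ is a shrinker.
\end{proof}

\begin{remark}\label{rem_negative}
If the curvatures of the $M_i$ are uniformly bounded, the conclusion also holds for $N$ of negative type. Indeed, apply \eqref{eq_weight2} to $h_i$ with $\phi=\zeta(f_i/t)\sqrt{1+f_i}$ and let $t\to\infty$. This bounds $\int f_i^2|h_i|^2$, so the second part of Lemma \ref{lem_limit} applies.
\end{remark}

\section{Quotients of cylinders}\label{sec_quot}

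To prove Theorem \ref{thm_quotient}, we must exclude that a loop which is essential in the limit becomes contractible far out in $M_i$. We do so through a global curvature bound. Let $\varphi_s$ denote the flow of $\nabla f$. We use the following consequence of two theorems of Li and Wang.

\begin{lemma}\label{lem_pseudo}
Given $n$ and $K,v>0$, there are $\kappa,s_0>0$ with the following property. Let $M^n$ be a shrinker with $\int_Me^{-f}\mathrm{d}V\ge v$, and suppose that $|\Rm|\le K$ on $B(y,1)$. Then $\vol B(y,r)\ge\kappa r^n$ for $r\le1$, and
\[
|\Rm|(\varphi_s(y))\le1/s\qquad\text{for }0<s\le s_0.
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{lwheat}, Perelman's entropy of $g$ is bounded below at all scales in terms of $n$ and $v$. This gives the volume bound, and hence a lower bound for the injectivity radius at $y$. So, for a uniform small $r_0$, the ball $B(y,r_0)$ is as close as we wish to a Euclidean ball in the bi-Lipschitz sense. As $R\ge0$, its local entropy then exceeds $-\delta_0(n)$, the threshold in the pseudolocality theorem \cite[Theorem 10.1]{lwheat}.

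That theorem applies, with no global curvature assumption, to the Ricci flow $g(t)=(1-t)\varphi_s^*g$, where $t=1-e^{-s}$. It gives $|\Rm_{g(t)}|(y)\le1/t$ for $0<t<c(n)r_0^2$. Therefore $|\Rm|(\varphi_s(y))\le(1-t)/t\le1/s$.
\end{proof}

\begin{proposition}\label{prop_curvature}
In the situation of Theorem \ref{thm_quotient}, let $\Lambda=\max_N|\Rm|$. Then $|\Rm|\le\Lambda+1$ on all of $M_i$ for large $i$.
\end{proposition}

\begin{proof}
This is clear if $q=0$. Let $q\geq1$, and suppose that the claim fails along a subsequence. Choose $z_i$ minimizing $f_i$ on the set $\{|\Rm|\ge\Lambda+1\}$, and put $b=f_i(z_i)$. Then $b\to\infty$, and $|\Rm|<\Lambda+1$ on $\{f_i<b\}$. The weighted volumes of the $M_i$ are bounded below, by convergence. We usually omit the index $i$, we pass to subsequences freely, and constants are independent of $i$.

\smallskip
\emph{Step 1: a larger region of bounded curvature.}
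Take $s_0$ from Lemma \ref{lem_pseudo} with $K=\Lambda+1$, and let $\theta=\min\{s_0/8,1/4\}$. Let $f(y)=(1-\theta)b$. Since $|\nabla\sqrt f|\le\frac12$, the ball $B(y,1)$ lies in $\{f<b\}$ for large $i$.

Along $\varphi_s(y)$ we have $\mathrm{d}f/\mathrm{d}s=f-R\le f$. Hence the trajectory stays in $\{f<b\}$ for $0\leq s\le\theta$. For $\theta\le s\le8\theta$, Lemma \ref{lem_pseudo} gives $|\Rm|\le1/\theta$. Thus $|\Rm|\le C$ and $\mathrm{d}f/\mathrm{d}s\ge f/2$ for $0\le s\le8\theta$, and
\[
f(\varphi_{8\theta}(y))\ge(1-\theta)e^{4\theta}b>(1+2\theta)b.
\]

Let $W=\{f<(1+2\theta)b\}$. The union of these trajectories with $\{f\le(1-\theta)b\}$ meets $W$ in a relatively open and closed set. Every component of $W$ contains a local minimum of $f$, at which $f=R=\frac n2-\Delta f\le\frac n2$. So this union covers $W$, and $|\Rm|\le C$ on $W$.

Since $f=R$ at critical points, there is a fixed $b_0>n$ such that all critical points of $f$ in $W$, and all those in the limit, lie in $\{f<b_0\}$. Hence $W$ deformation retracts onto $\{f\le b_0\}$. This set is a small perturbation of the corresponding sublevel set of $(N\times\R^q)/\Gamma$, which is a deformation retract of that space. We obtain $\Gamma$-coverings $\Omega_i\to W$ which converge to $N\times\R^q$. From now on we work on $\Omega_i$.

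\smallskip
\emph{Step 2: Dirichlet eigenfunctions.}
Let $u_0,\dots,u_q$ be the first $q+1$ orthonormal Dirichlet eigenfunctions of $\Delta_f$ on $D=\{f\le(1+\frac32\theta)b\}$, with eigenvalues $\sigma_0\leq\dots\leq\sigma_q$. The min-max principle gives $\sigma_0\to0$ and $\limsup\sigma_q\le\frac12$. By \eqref{eq_weight}, the integrals $\int fu_\alpha^2$ are bounded. Hence the $u_\alpha$ converge locally smoothly to orthonormal eigenfunctions on $N\times\R^q$. As $N$ is compact, it follows that $\sigma_\alpha\to\frac12$ for $\alpha\ge1$, and that $U=\sum_{\alpha\ge1}u_\alpha^2$ converges to a positive multiple of $|x|^2$.

Fix $\alpha\ge1$, and write $u=u_\alpha$, $\sigma=\sigma_\alpha$ and $\varepsilon=\sigma-\frac12$. On $D\cap\{f\ge b_0\}$, the function $w=u/\psi$ satisfies
\[
\Delta_fw+2\inner{\nabla\log\psi}{\nabla w}=(1-\sigma)w.
\]
It vanishes on $\partial D$ and is bounded on $\{f=b_0\}$. Since $\sigma<1$, the maximum principle bounds $w$. Therefore $|u|\le Cb$ on $D$.

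Put $c=(1+\theta)b$, and consider a ball of radius $b^{-1/2}$ centered in $\{f\le c+1\}$. After rescaling it to unit size, the curvature, $\nabla f$ and $\nabla^2f$ are bounded, and the ball is noncollapsed by Lemma \ref{lem_pseudo}. Elliptic regularity for \eqref{eq_soliton} bounds their higher derivatives on a smaller ball. Interior estimates for $\Delta_f$ and $\cL$ therefore hold on such balls, with constants which are polynomial in $b$. In particular, $|\nabla u|+|\nabla^2u|\le b^C$ on $\{f\le c+1\}$.

\smallskip
\emph{Step 3: the Hessians are exponentially small.}
Let $\chi=\zeta(f-c+1)^2$, with $\zeta$ as in Lemma \ref{lem_moments}, and let $\delta^2=\int\chi|\nabla^2u|^2$. Repeat the proof of Proposition \ref{prop_identity} with the factor $\chi$. The terms containing derivatives of $\chi$ are supported in $\{c\le f\le c+1\}$. By Step 2 and \eqref{eq_growth}, they are $O(\rho)$, where $\rho=b^Ce^{-c}$ for a sufficiently large fixed $C$. Thus
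\begin{align*}
\delta^2&=\varepsilon\sigma\int\chi u^2+O(\rho),\\
\int\chi\psi|\nabla^2u|^2&=-\varepsilon(1-\sigma)\int\chi\psi u^2+O(\rho),\\
\int\chi\psi u^2&=2\sigma\int\chi u^2+2\int\chi u\Delta u+O(\rho).
\end{align*}
Here $\int\chi u^2\to1$. Consequently $\delta\to0$ and $\int\chi\psi u^2\to1$.

We claim that $\delta^2=O(\rho)$. Otherwise $\rho/\delta^2\to0$ along a subsequence, and the first identity gives $\varepsilon/\delta^2\to2$. The tensor $h=\nabla^2u/\delta$ then satisfies $\int\chi|h|^2=1$ and $\int\chi\psi|h|^2\to-1$. Moreover, $\cL h=(1-\sigma)h$ and $\divf h=-(\varepsilon/\delta)\,\mathrm{d}u\to0$. Since the curvature is bounded, \eqref{eq_weight2} with $\phi=\sqrt{\chi(1+f)}$ yields
\[
\int\chi f^2|h|^2\le C\int\chi(1+f)|h|^2+O(\rho/\delta^2)\le C'.
\]
This contradicts Lemma \ref{lem_limit} and proves the claim.

It follows that the unweighted integral of $|\nabla^2u|^2$ over $\{f\le(1+\frac\theta2)b\}$ is $O(b^Ce^{-\theta b/2})$. The interior estimates for \eqref{eq_commute} now give, for large $i$ and $1\le\alpha\le q$,
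\begin{align}\label{eq_small}
|\nabla^2u_\alpha|+|\nabla^4u_\alpha|\le e^{-\theta b/8}\qquad\text{on }\{f\le b+1\}.
\end{align}

\smallskip
\emph{Step 4: transport of the curvature.}
Let $Y=\frac12\nabla U=\sum_{\alpha\ge1}u_\alpha\nabla u_\alpha$. By \eqref{eq_small}, at the points of $\{f\le b+1\}$ where $U\ge1$,
\[
\inner{\nabla f}{Y}=\sum_{\alpha\ge1}\big(\sigma_\alpha u_\alpha^2+u_\alpha\Delta u_\alpha\big)\ge\frac14.
\]
By Step 2, there is a fixed $b_1\ge b_0$ such that $U>1$ on $\{f=b_1\}$ for large $i$. The last inequality shows that $U$ increases along the gradient lines of $f$ leaving this level. Hence $U>1$ and $\inner{\nabla f}{Y}\ge\frac14$ throughout $\{b_1\le f\le b+1\}$. The integral curve of $-Y$ starting at a lift of $z_i$ therefore reaches $\{f=b_1\}$ in time at most $4b$.

By diffeomorphism invariance, $\inner{\nabla u_\alpha}{\nabla|\Rm|^2}$ is the first variation of $|\Rm|^2$ under the variation $2\nabla^2u_\alpha$ of the metric. It is thus bounded by $C(|\nabla^2u_\alpha|+|\nabla^4u_\alpha|)$. So $|\Rm|^2$ changes by at most $Cb^2e^{-\theta b/8}$ along our curve. At its endpoint, $|\Rm|\le\Lambda+o(1)$ by smooth convergence. This contradicts $|\Rm|(z_i)\ge\Lambda+1$.
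\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_quotient}]
By Proposition \ref{prop_curvature}, the critical points of $f_i$ lie in a fixed sublevel set. As in Step 1 above, we obtain $\Gamma$-coverings $\widetilde M_i\to M_i$, now complete, which converge to $N\times\R^q$. Theorem \ref{thm_main} and Remark \ref{rem_negative} give $\widetilde M_i=N_i\times\R^q$.

After rotations, the Euclidean coordinates of $\widetilde M_i$ converge to those of $N\times\R^q$. Their common zero set $N_i$ is connected, and it has a compact component converging to $N\times\{0\}$. Hence $N_i$ is compact and converges to $N$.

If $N$ is isolated, then $N_i$ is isometric to $N$ for large $i$. After suitable identifications, the deck actions are homomorphisms $\Gamma\to\operatorname{Isom}(N)\times\mathrm{O}(q)$ converging to the given one. Nearby homomorphisms from a finite group to a compact Lie group are conjugate. Hence $M_i$ is isometric to $(N\times\R^q)/\Gamma$.
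\end{proof}

\section{Proofs of Proposition \ref{prop_examples} and Theorem \ref{thm_cao}}\label{sec_final}

\begin{proof}[Proof of Proposition \ref{prop_examples}]
(i) At a minimum point we have $f=R$. So the hypothesis says that $\psi_N>-1$, and every $Q_d$ is positive definite. On a compact Einstein shrinker, $\psi_N=0$.

The non-Einstein compact K\"ahler shrinkers of complex dimension two are the toric solitons on the blowups of $\mathbb{CP}^2$ at one and two points \cite{wz}. In both cases $\psi_N=\xi s$, where $s=y_1+y_2$ on the anticanonical polygon. The polygons are $\{y_1,y_2\ge-1,\ |s|\le1\}$ and $\{|y_1|,|y_2|\le1,\ s\ge-1\}$. The constant $\xi$ is the zero of the decreasing function
\[
\xi\mapsto\int_{-1}^1s(2+s)e^{-\xi s}\,\mathrm{d}s,\qquad\text{respectively}\qquad
\xi\mapsto\int_{-1}^2s(2-|s|)e^{-\xi s}\,\mathrm{d}s.
\]
Both functions equal $2/3$ at $\xi=0$. At $\xi=1$ they equal $e-9/e<0$ and $e-4+4/e^2<0$. Hence $0<\xi<1$ and $\psi_N>-1$.

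(ii) If $k=4$ and $d\ge2$, then $\psi_N+d\ge f_N$, which is positive except possibly at one point. For $d=1$ there is nothing to check.

For (iii) and the last assertion, only the sign of $Q_2(\Ric)$ is needed. Write $\psi=\psi_N$. Integrating the identity $\Delta_fR=R-2|\Ric|^2$ against $1$ and against $\psi$ gives $2\int|\Ric|^2=\int R$ and $\int\psi|\Ric|^2=\int\psi R$. Since $\nabla R=2\Ric(\nabla f)$, we obtain
\[
Q_2(\Ric)=\int(\psi+1)R=\int\big(R+2\Ric(\nabla f,\nabla f)\big).
\]
This proves (iii). On the other hand, $R=\psi+\frac k2-|\nabla f|^2$, while \eqref{eq_psi} gives $\int|\nabla f|^2=\int\psi^2$ and $2\int\psi|\nabla f|^2=\int\psi^3$. Therefore $Q_2(\Ric)=\frac12\int(k-\psi^3)$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cao}]
Suppose that shrinkers $M_i$ of constant scalar curvature converge to a rigid shrinker. By Proposition \ref{prop_examples}(i) and Theorem \ref{thm_quotient}, $M_i$ is eventually a finite quotient of $N_i\times\R^q$ with $N_i$ compact. On $N_i$, the function $\Delta f=\frac k2-R$ is constant. So $f$ is constant and $N_i$ is Einstein. This proves openness.

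A limit of rigid shrinkers has parallel Ricci tensor. It then has constant scalar curvature and is radially flat, so it is rigid by \cite[Theorem 1.2]{pw}. This proves closedness.

If the gap statement fails, there are nonrigid shrinkers $M_i$ of constant scalar curvature with $|\Rm|\le\Lambda$, $\vol(F_i)\ge v$ and $\int_{F_i}|\II|^2\,\mathrm{d}V_{F_i}\to0$. We may assume that $R=k/2$ for a fixed integer $0<k<n$, since the two extreme values give the Gaussian soliton and Einstein manifolds. Put $q=n-k$.

The function $r=2\sqrt{f_i-k/2}$ has unit gradient off $F_i$, and it is the distance to $F_i$. Since $\Delta f_i=q/2$, the flow $\varphi_s$ multiplies $r$ by $e^{s/2}$ and volumes by $e^{qs/2}$. Hence $t^{-q}\vol\{r\le t\}$ is constant in $t$. Letting $t\to0$, we find $\vol\{r\le1\}=\omega_q\vol(F_i)\ge\omega_qv$, where $\omega_q$ is the volume of the unit ball of $\R^q$. By \eqref{eq_growth}, this set has uniformly bounded diameter, so the sequence does not collapse. By Shi's estimates and Cheeger--Gromov compactness, a subsequence converges to a shrinker $M$ with $R=k/2$.

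Let $F$ be the focal set of $M$. Along $F$, the Hessian of $f$ is one half of the normal projection. In a tubular neighborhood of $F$, consider the points where the derivative of $f_i$ along the normal discs vanishes. By the implicit function theorem, they form a connected $k$-manifold which converges smoothly to $F$. It contains the closed $k$-manifold $F_i$, and so it equals $F_i$. Therefore $F$ is totally geodesic.

By \cite[Corollary 1.1]{lloqwz}, a shrinker with constant scalar curvature and totally geodesic focal set is rigid. So $M$ is rigid. By openness, $M_i$ is rigid for large $i$, a contradiction.
\end{proof}

\end{document}
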